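\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\mc}{\mathcal}
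\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Hinf}{H^{\infty}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Functional calculus from kernel bounds]{Functional calculus from heat kernel and resolvent bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a sectorial operator on $L^2$ whose analytic semigroup satisfies Gaussian or Poisson upper bounds has a bounded $\Hinf$-calculus. The underlying set is any measurable subset of a doubling space. The operator need not be accretive, and no regularity or cancellation of the kernel is required. Hence the hypothesis of a bounded calculus on $L^2$ can be deleted from the extrapolation theorems of Duong--Robinson and Duong--McIntosh.

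More generally, off-diagonal bounds and local compactness of the resolvent suffice. As an application, parameter-elliptic boundary value problems with merely continuous leading coefficients have a bounded $\Hinf$-calculus on $L^p$-spaces with Muckenhoupt weights.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The $\Hinf$-calculus of \cite{CDMY96,Mc86} is the usual route to bounded imaginary powers, to the description of fractional domains and to stochastic maximal regularity, see \cite{Ha06,HNVW17,NVW12}. It does not follow from sectoriality, not even on a Hilbert space \cite{MY90}. The analysis of a differential operator therefore has two stages. One first estimates the resolvent or the semigroup. The calculus is then obtained by a separate argument, which is usually harder and often needs stronger assumptions. The work of Lindemulder, Lorist, Roodenburg and Veraar \cite{LLRV24} on the Laplacian in weighted Sobolev spaces follows this pattern; see also \cite{LV20} and the subsequent papers \cite{LLRV25,Ro26}. The main methods for the second stage are the following.

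\begin{enumerate}[(i)]
\item \emph{Extrapolation.} Upper bounds for the heat kernel transfer the calculus from $L^2$ to $L^p$ \cite{DM99,DR96} and to weighted spaces \cite{Ma04}, and so do off-diagonal bounds \cite{BK03}. These theorems assume the calculus on $L^2$. In applications it almost always comes from self-adjointness or accretivity.
\item \emph{Perturbation of constant coefficients.} The calculus is not stable under small perturbations, so this method costs regularity. For general elliptic boundary value problems, continuous leading coefficients suffice for sectoriality and maximal regularity \cite{DHP03}, whereas the calculus in \cite{DDHPV04} requires H\"older continuity. On $\RR^d$ this gap was closed in \cite{DS97,DY02}.
\item \emph{$T(b)$ theorems.} These go back, for square functions, to \cite{Se90}, and they led to the solution of the Kato problem \cite{AHLMT02,AKM06}. Closest to our results is \cite{HMP08}, where the calculus of perturbed Hodge--Dirac operators is deduced from randomised resolvent bounds. In these works an unperturbed operator supplies cancellation, a Poincar\'e inequality and a Littlewood--Paley theory.
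\end{enumerate}

In this paper we show that on $L^2$ the second stage is automatic as soon as the estimates of the first stage are local, improve integrability and give local compactness. All three properties follow from heat kernel bounds, and also from the standard a priori estimates for elliptic problems. No form, symbol or unperturbed operator is needed.

\subsection{Main results}

Let $(\XX,\rho)$ be a metric space with a Borel measure $\mu$ such that $V(x,t):=\mu(B(x,t))\in(0,\infty)$ and, for some $C_\XX,D>0$,
\begin{equation}\label{eq:doubling}
V(x,\lambda t)\le C_\XX\lambda^D V(x,t),\qquad x\in\XX,\ t>0,\ \lambda\ge1.
\end{equation}
Let $\OO\subseteq\XX$ be measurable, let $N\in\NN_1$ and write $L^p:=L^p(\OO;\CC^N)$. The main example is $\XX=\RR^d$ with $D=d$.

\begin{theorem}[Kernel bounds imply the $\Hinf$-calculus]\label{thm:kernel}
Let $A$ be a sectorial operator on $L^2$ with $\om(A)<\frac\pi2$. Suppose that there are $m,\eps,M>0$ such that, for every $t>0$, the operator $e^{-t^mA}$ has an integral kernel $k_t$ with
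\begin{equation}\label{eq:poisson}
|k_t(x,y)|\le\frac{M}{V(x,t)+V(y,t)}\Big(1+\frac{\rho(x,y)}{t}\Big)^{-D-\eps}\quad\text{for a.e. }x,y\in\OO.
\end{equation}
Then $A$ has a bounded $\Hinf$-calculus of angle $\om_{\Hinf}(A)=\om(A)$.
\end{theorem}

Pointwise bounds are not available for many operators with rough coefficients. We therefore consider two weaker conditions on a family $(S_t)_{t>0}$ of bounded operators on $L^2$. The first is that, for some $\eps,M>0$ and $1\le p\le2\le q\le\infty$ with $p<q$,
\begin{equation}\label{eq:OD}
\|\one_{B(x,t)}S_t\one_{B(y,t)}\|_{L^p\to L^q}\le M\big(V(x,t)+V(y,t)\big)^{\frac1q-\frac1p}\Big(1+\frac{\rho(x,y)}{t}\Big)^{-D-\eps}
\end{equation}
for all $x,y\in\XX$ and $t>0$. The second is the uniform local compactness
\begin{equation}\label{eq:LC}
\lim_{n\to\infty}\ \sup_{x,y\in\XX,\,t>0}s_n\big(\one_{B(x,t)}S_t\one_{B(y,t)}\big)=0,
\end{equation}
where $s_n(T)$ is the distance in $\mc L(L^2)$ from $T$ to the operators of rank less than $n$.

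\begin{theorem}[$\Hinf$-calculus from local estimates]\label{thm:general}
Let $A$ be a sectorial operator on $L^2$ and let $m>0$. Consider either of the following families:
\begin{enumerate}[(i)]
\item $S_t=(1+t^mA)^{-\ell}$ for some $\ell\in\NN_1$, or,
\item $S_t=e^{-t^mA}$, provided that $\om(A)<\frac\pi2$.
\end{enumerate}
If \eqref{eq:OD} and \eqref{eq:LC} hold, then $A$ has a bounded $\Hinf$-calculus of angle $\om_{\Hinf}(A)=\om(A)$.
\end{theorem}

We apply this to boundary value problems. Let $\OO\subseteq\RR^d$ be a bounded Lipschitz domain, let $m\in\NN_1$ and consider a differential operator and finitely many boundary operators
\[
\mc A=\sum_{|\alpha|\le m}a_\alpha\partial^\alpha,\qquad \mc B_j=\sum_{|\beta|\le m_j}b_{j\beta}\partial^\beta,\qquad m_j<m,
\]
with $a_\alpha\in L^\infty(\OO;\CC^{N\times N})$ and $b_{j\beta}\in W^{m-m_j,\infty}(\OO;\CC^{1\times N})$. For $p\in(1,\infty)$ let $A_p$ be the operator $\mc A$ on $L^p$ with domain $\{u\in W^{m,p}:\Tr\mc B_ju=0\text{ for all }j\}$. Put
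\[
\|u\|_{k,p,\lambda}:=\sum_{|\alpha|\le k}|\lambda|^{\frac{k-|\alpha|}{m}}\|\partial^\alpha u\|_{L^p}.
\]
Fix $\om\in(0,\pi)$. We say that $(\mathrm E_p)$ holds if there are $C,\lambda_p\ge1$ such that, for all $\lambda\in\Sigma_{\pi-\om}$ with $|\lambda|\ge\lambda_p$, the operator $\lambda+A_p$ is surjective and
\begin{equation}\label{eq:apriori}
\|u\|_{m,p,\lambda}\le C\Big(\|(\lambda+\mc A)u\|_{L^p}+\sum_j\|g_j\|_{m-m_j,p,\lambda}\Big)
\end{equation}
whenever $u\in W^{m,p}$, $g_j\in W^{m-m_j,p}$ and $\Tr g_j=\Tr\mc B_ju$. This is the classical a priori estimate with a parameter.

\begin{theorem}[$\Hinf$-calculus for boundary value problems]\label{thm:BVP}
The following assertions hold.
\begin{enumerate}[(i)]
\item\label{it:BVP1} If $(\mathrm E_2)$ holds, then $\nu+A_2$ has a bounded $\Hinf$-calculus of angle at most $\om$ for all large $\nu>0$.
\item\label{it:BVP2} Suppose that $(\mathrm E_p)$ holds for all $p\in(1,\infty)$. Let $p\in(1,\infty)$ and let $w$ be in the Muckenhoupt class $A_p(\RR^d)$. Then for all large $\nu>0$ and all $\sigma\in(\om,\pi)$ there is a $C>0$ such that
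\[
\|f(\nu+A_2)u\|_{L^p(w)}\le C\|f\|_{\Hinf(\Sigma_\sigma)}\|u\|_{L^p(w)},\qquad f\in\Hinf_0(\Sigma_\sigma),\ u\in L^\infty.
\]
In particular, $\nu+A_p$ has a bounded $\Hinf$-calculus of angle at most $\om$ for large $\nu$.
\end{enumerate}
\end{theorem}

Under the hypotheses of the next corollary, $(\mathrm E_p)$ holds for all $p\in(1,\infty)$ by \cite[Theorem 2.1]{ADF97}. Thus for scalar problems on bounded domains the H\"older condition of \cite{DDHPV04} is not needed.

\begin{corollary}
Let $N=1$, let $m$ be even and let $\OO$ be a bounded $C^m$-domain. Assume that $a_\alpha\in C(\overline\OO)$ for $|\alpha|=m$, that $b_{j\beta}\in C^{m-m_j}(\overline\OO)$, and that $(\lambda+\mc A,\mc B_1,\dots,\mc B_{m/2})$ is parameter-elliptic and satisfies the Lopatinskii--Shapiro condition for $\lambda\in\overline{\Sigma_{\pi-\om}}$. Then the conclusions of Theorem \ref{thm:BVP} hold.
\end{corollary}

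\begin{remark}\hspace{2em}
\begin{enumerate}[(i)]
\item The kernel bounds under which the calculus is extrapolated in \cite{DM99,DR96,Ma04} imply \eqref{eq:poisson}. By Theorem \ref{thm:kernel}, the assumption of a calculus on $L^2$ is redundant in those results. For example, on any measurable subset of $\RR^d$, Gaussian bounds for a scalar semigroup on a sector give a bounded calculus on $L^p(w)$ for all $p\in(1,\infty)$ and $w\in A_p(\RR^d)$.
\item Weights outside the Muckenhoupt class can be reached by conjugation. The kernel of the Dirichlet heat semigroup $T(z)$ on $\RR^d_+$ is bounded by a Gaussian times $\min\{1,x_1y_1/|z|\}$ on each proper subsector of $\CC_+$. Hence $x_1^sT(z)x_1^{-s}$ has Gaussian bounds for $s\in[0,1]$, and (i) gives the calculus on $L^p(\RR^d_+,x_1^\gamma)$ for $-1<\gamma<2p-1$. This recovers, from the size of the kernel alone, the scalar case of the calculus in \cite{LV20} on which the induction in \cite{LLRV24} is based.
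\item Condition \eqref{eq:LC} and the finiteness of $N$ cannot both be dropped. Let $B$ be a sectorial operator on $\ell^2$ of angle less than $\frac\pi2$ without a bounded calculus. Then $-\Delta+B$ on $L^2(\RR^d;\ell^2)$ has an operator-valued kernel with Gaussian bounds. It has no bounded calculus, as one sees by taking the Fourier transform and letting $\xi\to0$.
\item We make no claim about $\mathrm{UMD}$-valued spaces or about Sobolev spaces of positive order, both of which are covered for the Laplacian in \cite{LLRV24}.
\end{enumerate}
\end{remark}

All of these results follow from a quadratic estimate for commuting approximations of the identity, Theorem \ref{thm:QE}. The classical proofs of such estimates replace a function on a cube by its mean. In our setting constants play no role, and the functions that are nearly fixed by $S_t$ may be rough and may change from scale to scale. We show that they lie close to subspaces of bounded dimension, with errors that are summable over all scales. We then prove a $T(b)$ theorem for an arbitrary moving family of such subspaces.

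\subsection{Outline}
Section \ref{sec:prelim} contains the definitions. The finite-dimensional $T(b)$ theorem is proved in Section \ref{sec:Tb}. In Section \ref{sec:weights} we construct a tree of weights that takes the place of the dyadic cubes, and in Section \ref{sec:finite} we carry out the reduction to bounded dimension. Section \ref{sec:QE} contains the quadratic estimate and the proofs of Theorems \ref{thm:kernel} and \ref{thm:general}. Boundary value problems are treated in Section \ref{sec:BVP}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\NN_0=\{0,1,\dots\}$ and $\NN_1=\{1,2,\dots\}$. Functions on $\OO$ are extended by zero, $\|\cdot\|$ is the norm of $L^2$ or of $\mc L(L^2)$, and $\langle F\rangle_B$ is the mean of $F$ over $B$. A quadratic form and the associated sesquilinear form are denoted by the same letter. The symbols $\lesssim$ and $\eqsim$ stand for one-sided and two-sided estimates up to a constant.

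\subsection{The holomorphic functional calculus}
Let $\Sigma_\sigma:=\{z\ne0:|\arg z|<\sigma\}$. A closed, injective operator $A$ with dense domain and dense range is \emph{sectorial} if $\lambda(\lambda-A)^{-1}$ exists and is uniformly bounded outside $\overline{\Sigma_\sigma}$ for some $\sigma\in(0,\pi)$. The infimum of these $\sigma$ is $\om(A)$. Let $\Hinf_0(\Sigma_\sigma)$ consist of the holomorphic functions with $|f(z)|\lesssim\min\{|z|,|z|^{-1}\}^s$ for some $s>0$. For such $f$ and $\sigma>\om(A)$, the operator $f(A)$ is defined by the Cauchy integral. We say that $A$ has a \emph{bounded $\Hinf$-calculus} if $\|f(A)\|\lesssim\|f\|_{\Hinf(\Sigma_\sigma)}$ on $\Hinf_0(\Sigma_\sigma)$ for some $\sigma\in(\om(A),\pi)$, and $\om_{\Hinf}(A)$ is the infimum of these $\sigma$.

\begin{theorem}[{\cite{Mc86}, \cite[Theorem 7.3.1]{Ha06}}]\label{thm:Mc}
Let $A$ be sectorial on a Hilbert space, let $\sigma\in(\om(A),\pi)$ and let $0\ne\psi\in\Hinf_0(\Sigma_\sigma)$. If
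\[
\int_0^\infty\big(\|\psi(tA)u\|^2+\|\psi(tA)^*u\|^2\big)\frac{\dd t}{t}\lesssim\|u\|^2
\]
for all $u$, then $A$ has a bounded $\Hinf$-calculus and $\om_{\Hinf}(A)=\om(A)$.
\end{theorem}

\subsection{Approximations of the identity}
\begin{definition}
A strongly measurable family $(S_t)_{t>0}$ of commuting bounded operators on $L^2$ is \emph{admissible} if it satisfies \eqref{eq:OD}, \eqref{eq:LC} and
\begin{equation}\label{eq:AO}
\|(1-S_s)S_t\|\le M(s/t)^\eps,\qquad 0<s\le t.
\end{equation}
Its \emph{data} are $C_\XX,D,M,\eps,p,q$ and the rate of convergence in \eqref{eq:LC}. We put $\Theta_t:=(1-S_t)S_t$.
\end{definition}

All conditions persist if $\eps$ is decreased. If $(S_t)$ is admissible, then so is $(S_t^*)$, with $(q',p')$ in place of $(p,q)$.

\subsection{Trees}
A \emph{tree} is a probability space with a filtration $(\mc F_k)_{k\ge0}$ such that $\mc F_0$ is trivial and each $\mc F_k$ is generated by a countable partition into sets of positive probability. These sets are the \emph{nodes of level $k$}, and a node always carries its level. The \emph{descendants} of a node $P$ of level $k$ are the nodes of level $l\ge k$ contained in it, and its \emph{children} are those of level $k+1$. We write $\PP_P$ and $\EE_P$ for probability and expectation conditional on $P$.

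We use two conventions throughout. \emph{The level of a node called $P$ is $k$. If $Z_P$ is an object indexed by nodes, then $Z_l$ is the random object that equals $Z_{P'}$ on each node $P'$ of level $l$.}

\section{A finite-dimensional \texorpdfstring{$T(b)$}{T(b)} theorem}\label{sec:Tb}

Fix a tree and $J,n\in\NN_1$. For each node $P$ of level at most $J$, let $F_P$ be a Hilbert space of dimension at most $n$ and let $a_P\ge0$ be an operator on $F_P$. For each child $P'$ of $P$ of level at most $J$, let $U_{P'}:F_P\to F_{P'}$ be linear. We assume that
\[
L_P:=I-\EE_P[U_{k+1}^*U_{k+1}]\ge0.
\]
Terms of level $J+1$ are read as zero, so that $L_P=I$ if $k=J$.

A \emph{trajectory} starting at a node $P_*$ consists of vectors $\xi_P\in F_P$ and numbers $\delta_P\ge0$, indexed by the descendants of $P_*$ of level at most $J$, such that
\begin{equation}\label{eq:traj}
|(\xi_P,g)|\le\delta_P(L_Pg,g)^{1/2}+\EE_P|(\xi_{k+1},U_{k+1}g)|,\qquad g\in F_P.
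\end{equation}
If $P_*$ has level $k_*$, the \emph{energy} and the \emph{output} of the trajectory are
\[
\mc E:=\EE_{P_*}\sum_{l=k_*}^J\delta_l^2\qquad\text{and}\qquad\mc S:=\EE_{P_*}\sum_{l=k_*}^J(a_l\xi_l,\xi_l).
\]

\begin{theorem}\label{thm:Tb}
Let $K\ge2$. Suppose that for every node $P$ of level at most $J$ and every $\xi\in F_P$ there is a trajectory starting at $P$ with $\xi_P=\xi$ and $\mc E+\mc S\le K|\xi|^2$. Then every trajectory satisfies $\mc S\le C\mc E$, where $C$ only depends on $n$ and $K$.
\end{theorem}

If $F_P=\CC$ and $U_P=1$, every martingale is a trajectory and this is a local $T(b)$ theorem for square functions. The recursion in Step 1 below is the Riccati equation of linear filtering. Steps 2 and 3 adapt the proof of the matrix weighted Carleson embedding theorem by Culiuc and Treil \cite{CT19}. An average over the parameter $\lambda$ replaces the usual stopping time argument.

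\begin{proof}
We begin with an observation. For the children $P'$ of $P$, let $Y_{P'}>0$ be operators on $F_{P'}$ that are uniformly bounded together with their inverses. Put $Y:=L_P+\EE_P[U_{k+1}^*Y_{k+1}U_{k+1}]$. Taking $g=Y^{-1}\xi_P$ in \eqref{eq:traj} and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:jensen}
(Y^{-1}\xi_P,\xi_P)\le\delta_P^2+\EE_P(Y_{k+1}^{-1}\xi_{k+1},\xi_{k+1}).
\end{equation}
The choice $Y_{P'}=I$ gives $|\xi_P|^2\le\EE_P\sum_{l=k}^J\delta_l^2$. The hypothesis implies $a_P\le K$. Hence every trajectory of finite energy has finite output.

\textit{Step 1: the Riccati recursion.} For $\lambda,r\in[0,1]$ define, by backward induction on the level,
\[
\Phi_P(0):=L_P+\EE_P[U_{k+1}^*\Phi_{k+1}(1)U_{k+1}],\qquad\Phi_P(r):=\big(\Phi_P(0)^{-1}+r\lambda a_P\big)^{-1}.
\]
By induction these operators are positive definite, non-increasing in $\lambda$ and equal to $I$ at $\lambda=0$. They are smooth in $(\lambda,r)$, and their inverses and derivatives are bounded uniformly in $P$ by constants depending on $J$. Here one may differentiate under $\EE_P$ because $\EE_P\|U_{k+1}\|^2\le n$.

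Iterating \eqref{eq:jensen} shows that $(\Phi_P(1)^{-1}\xi_P,\xi_P)\le\mc E+\lambda\mc S$ for every trajectory starting at $P$. The hypothesis therefore yields $K^{-1}\le\Phi_P(r)\le I$. Put
\[
\Gamma:=-\lambda\partial_\lambda\Phi\ge0,\qquad h:=\tr(\Gamma\Phi^{-1})=-\lambda\partial_\lambda\log\det\Phi.
\]
Then for all $P$ and $r$,
\begin{equation}\label{eq:logdet}
\int_0^1h_P(r)\frac{\dd\lambda}{\lambda}\le n\log K.
\end{equation}

\textit{Step 2: a differential inequality.} Fix a trajectory of finite energy, $\lambda\in(0,1]$ and $s>0$. Let $Y:=\Phi+s\Gamma$ and
\[
\zeta^s_P(r):=\Phi_P(r)Y_P(r)^{-1}\xi_P=\big(I+s\Gamma_P(r)\Phi_P(r)^{-1}\big)^{-1}\xi_P.
\]
The recursion gives $Y_P(0)=L_P+\EE_P[U_{k+1}^*Y_{k+1}(1)U_{k+1}]$. Suppressing $P$, we have $\partial_r\Phi=-\lambda\Phi a\Phi$ and thus $\partial_r\Gamma=\lambda(\Phi a\Phi-\Gamma a\Phi-\Phi a\Gamma)$. It follows that
\[
\partial_rY=\lambda\big((s+1)\Phi a\Phi-Ya\Phi-\Phi aY\big)
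\]
and consequently
\[
\partial_r(Y^{-1}\xi,\xi)=-\lambda(s+1)(a\zeta^s,\zeta^s)+2\lambda\Re(a\zeta^s,\xi)\le-\lambda s(a\zeta^s,\zeta^s)+\lambda(a\xi,\xi).
\]
We integrate over $r$, apply \eqref{eq:jensen} at $r=0$ and sum over the levels. The terms $\EE_{P_*}(Y_l(1)^{-1}\xi_l,\xi_l)$ are finite and telescope, which leaves
\begin{equation}\label{eq:bellman}
s\,\EE_{P_*}\sum_l\int_0^1\big(a_l\zeta_l^s(r),\zeta_l^s(r)\big)\dd r\le\mc S+\lambda^{-1}\mc E.
\end{equation}

\textit{Step 3: extrapolation to $s=0$.} The eigenvalues of $\Gamma\Phi^{-1}$ are non-negative and add up to $h$, so $\Delta(s):=\det(I+s\Gamma\Phi^{-1})$ lies in $[1,e^{sh}]$. By Cramer's rule, $s\mapsto\Delta(s)\zeta^s$ is a polynomial of degree less than $n$ with value $\xi$ at $s=0$. Its $n$-th differences vanish. With $\sigma:=e^24^{n+1}n$ this gives
\[
\xi=\sum_{i=1}^n(-1)^{i+1}\binom ni\Delta(i\sigma)\zeta^{i\sigma}.
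\]
If $n\sigma h\le1$, we conclude that $(a\xi,\xi)\le e^24^n\sum_{i=1}^n(a\zeta^{i\sigma},\zeta^{i\sigma})$. Together with \eqref{eq:bellman} this shows
\[
\EE_{P_*}\sum_l(a_l\xi_l,\xi_l)\int_0^1\one_{\{n\sigma h_l(r)\le1\}}\dd r\le\tfrac14\big(\mc S+\lambda^{-1}\mc E\big).
\]
Let $T:=2n^2\sigma\log K$ and average over $\lambda\in[e^{-T},1]$ with respect to the probability measure $\dd\lambda/(T\lambda)$. By \eqref{eq:logdet}, for fixed $P$ and $r$ the set where $n\sigma h_P(r)>1$ has measure at most $\frac12$. Hence $\frac12\mc S\le\frac14(\mc S+e^T\mc E)$. Since $\mc S<\infty$, we obtain $\mc S\le e^T\mc E$.
\end{proof}

\section{Weighted spaces on a tree}\label{sec:weights}

From here until the proof of Theorem \ref{thm:QE} is complete, $(S_t)$ is an admissible family, $\alpha:=\eps/2$, and implicit constants only depend on the data. Because $S_t$ has tails, we localise with slowly decaying weights instead of indicator functions.

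\subsection{The weights}
For each $t>0$, use a maximal $t$-separated set to choose a countable Borel partition $\QQ_t$ of $\XX$ with $B(x_Q,t/2)\subseteq Q\subseteq B(x_Q,t)$ for $Q\in\QQ_t$. By \eqref{eq:doubling}, a ball of radius $r\ge t$ contains $\lesssim(r/t)^D$ of the points $x_Q$.

\begin{lemma}\label{lem:sum}
Let $0<s\le t$, $\alpha\le\beta\le\gamma\le\eps$, $z\in\XX$ and $v:=(1+\rho(\cdot,z)/t)^{-D-\beta}$. Then
\[
\sum_{Q\in\QQ_s}\Big(1+\frac{\rho(x,x_Q)}{s}\Big)^{-D-\gamma}v(x_Q)\lesssim v(x),\qquad x\in\XX,
\]
and the terms with $\rho(x,x_Q)>t$ contribute $\lesssim(s/t)^\gamma v(x)$.
\end{lemma}
\begin{proof}
If $\rho(x,x_Q)\le t+\rho(x,z)/2$, then $v(x_Q)\lesssim v(x)$. By counting, the first factors add up to $\lesssim1$, and to $\lesssim(s/t)^\gamma$ over $\rho(x,x_Q)>t$. For the remaining $Q$ the first factor is $\lesssim(s/t)^{D+\gamma}v(x)$, while $\sum_Qv(x_Q)\lesssim(t/s)^D$.
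\end{proof}

Let $t_0>0$ and $t_k:=\theta^kt_0$, where $\theta$ is chosen in the next lemma. For $Q\in\QQ_{t_k}$ put $v_Q:=(1+\rho(\cdot,x_Q)/t_k)^{-D-\alpha}$. Then $\int v_Q\dd\mu\eqsim\mu(Q)$ and $\sum_{Q\in\QQ_{t_k}}v_Q\eqsim1$. Fix $Q_0\in\QQ_{t_0}$. No constant below depends on $t_0$ or $Q_0$.

\begin{lemma}\label{lem:tree}
There are $\theta\in(0,\frac12]$ and $\Lambda\ge1$, and functions $W_P:\XX\to(0,\infty)$ indexed by the sequences $P=(Q_0,\dots,Q_k)$ with $Q_j\in\QQ_{t_j}$, such that $W_{(Q_0)}=v_{Q_0}$ and
\begin{enumerate}[(i)]
\item $W_P=\sum_{Q\in\QQ_{t_{k+1}}}W_{(P,Q)}$,
\item\label{it:tree2} $\log W_P$ is Lipschitz with constant $4(D+\alpha)/t_k$,
\item\label{it:tree3} $\sup W_P/v_{Q_k}\le\Lambda\inf W_P/v_{Q_k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $W_P$, define
\[
\widetilde W:=\sum_{Q\in\QQ_{t_{k+1}}}W_P(x_Q)v_Q,\qquad W_{(P,Q)}:=W_P(x_Q)\,v_Q\,W_P/\widetilde W.
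\]
Then (i) holds. By \ref{it:tree2}, the terms of $\widetilde W(x)$ with $\rho(x,x_Q)\le t_k$ add up to $\eqsim W_P(x)$. By \ref{it:tree3} and Lemma \ref{lem:sum}, the others contribute $\lesssim\Lambda\theta^\alpha W_P(x)$. Thus $c\le\widetilde W/W_P\le C(1+\Lambda\theta^\alpha)$ with $c\le C$ independent of $\Lambda$ and $\theta$. If $\Lambda:=2C/c$ and $\theta^\alpha\le1/\Lambda$, then \ref{it:tree3} passes to $(P,Q)$. Finally, $\log v_Q$ and $\log\widetilde W$ are Lipschitz with constant $(D+\alpha)/t_{k+1}$. Since $\theta\le\frac12$, property \ref{it:tree2} passes to $(P,Q)$ as well.
\end{proof}

Choose a random point $X\in\XX$ with density proportional to $v_{Q_0}$. Given $X$, generate a random sequence $(Q_0,Q_1,\dots)$ by moving from $P$ to $(P,Q)$ with probability $W_{(P,Q)}(X)/W_P(X)$. This defines a tree whose nodes are the sequences $P=(Q_0,\dots,Q_k)$. We write $Q_P:=Q_k$ and $x_P:=x_{Q_k}$. The conditional density of $X$ given $P$ is $w_P:=W_P/\int W_P\dd\mu$, and
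\begin{equation}\label{eq:wP}
w_P\eqsim v_{Q_P}/\mu(Q_P),\qquad\EE_Pw_l=w_P\quad(l\ge k).
\end{equation}
In particular $\PP_P(\rho(X,x_P)>Rt_k)\lesssim R^{-\alpha}$. Using this at the levels $k$ and $l$, we find an $R_0\ge1$ such that
\begin{equation}\label{eq:near}
\PP_P\big(\rho(x_l,x_P)\le R_0t_k\big)\ge\tfrac12,\qquad l\ge k.
\end{equation}

Let $\|\cdot\|_P$ and $(\cdot,\cdot)_P$ be the norm and inner product of $L^2(\OO,w_P;\CC^N)$. Any two of these norms are equivalent, although not uniformly. We denote the common underlying space by $\WW$. It contains $L^2$ as a dense subspace.

\subsection{Weighted estimates}
We abbreviate $S_j:=S_{t_j}$, $\Theta_j:=\Theta_{t_j}$ and $T_j:=S_j^*$. When a node $P$ is given, $B^\dagger=w_P^{-1}B^*w_P$ denotes the adjoint of an operator $B$ with respect to $(\cdot,\cdot)_P$.

Let $j\ge k$. For $Q,R\in\QQ_{t_j}$, \eqref{eq:OD} and H\"older's inequality give
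\[
\|\one_QS_j\one_R\|+\|\one_QT_j\one_R\|\lesssim c_{QR}:=(1+\rho(x_Q,x_R)/t_j)^{-D-\eps}.
\]
Suppose that an operator $B$ satisfies $\|\one_QB\one_R\|\le c_{QR}$ and $\sup_Q\sum_R\|\one_QB\one_R\|\le b$. Then $\|\one_QBg\|^2\le b\sum_Rc_{QR}\|\one_Rg\|^2$, and Lemma \ref{lem:sum} yields
\begin{equation}\label{eq:schur}
\|B\|_{\mc L(L^2(v))}^2\lesssim b,\qquad v=(1+\rho(\cdot,x_P)/t_k)^{-D-\beta},\quad\beta\in\{\alpha,\eps\}.
\end{equation}

\begin{lemma}\label{lem:weighted}
There is a $\kappa>0$ such that for every node $P$, all $j\ge i\ge k$ and all $g\in\WW$,
\begin{enumerate}[(i)]
\item\label{it:w1} $\|S_jg\|_P+\|T_jg\|_P\lesssim\|g\|_P$,
\item\label{it:w2} $\|(1-S_j)S_ig\|_P\lesssim(t_j/t_i)^\kappa\|g\|_P$,
\item\label{it:w3} $\|(T_j-S_j^\dagger)g\|_P\lesssim(t_j/t_k)^\kappa\|g\|_P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion \ref{it:w1} is \eqref{eq:schur} with $\beta=\alpha$. By \eqref{eq:schur} with $\beta=\eps$, the operators $(1-S_j)S_i$ are uniformly bounded on the corresponding space $L^2(v)$. Stein--Weiss interpolation between this bound and \eqref{eq:AO} gives \ref{it:w2}.

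For \ref{it:w3} let $\delta:=(t_j/t_k)^{1/2}$. Write $S_j=S'+S''$, where $S'$ is the sum of the blocks $\one_QS_j\one_R$ with $\rho(x_Q,x_R)\le\delta t_k$. For such a block, Lemma \ref{lem:tree}\ref{it:tree2} gives $(w_P/w_P(x_Q))^{\pm1}=1+O(\delta)$ on $Q\cup R$. Hence the blocks of $(S')^*-(S')^\dagger$ have norm $\lesssim\delta c_{QR}$, and by \eqref{eq:schur} this operator has norm $\lesssim\delta$ with respect to $\|\cdot\|_P$. For $S''$ and $(S'')^*$ we can use \eqref{eq:schur} with $b\lesssim\delta^\eps$. Since $(S'')^\dagger$ has the same weighted norm as $S''$, assertion \ref{it:w3} follows.
\end{proof}

\subsection{Smooth functions}
We measure smoothness by the rate at which $T_jg$ converges to $g$. Put
\[
[g]_P^2:=\sum_{j\ge k}(t_k/t_j)^\kappa\|(1-T_j)g\|_P^2,\qquad\tn{g}_P^2:=\|g\|_P^2+[g]_P^2.
\]
The space $\HH:=\{g\in\WW:[g]_P<\infty\}$ does not depend on $P$ and is a Hilbert space for each norm $\tn{\cdot}_P$. By \eqref{eq:wP},
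\begin{equation}\label{eq:decay}
\EE_P\|g\|_l^2=\|g\|_P^2,\qquad\EE_P[g]_l^2\le\theta^{\kappa(l-k)}[g]_P^2,\qquad l\ge k.
\end{equation}
Since $(1-S_j^\dagger)\Theta_k^\dagger=\big((1-S_k)(1-S_j)S_k\big)^\dagger$, Lemma \ref{lem:weighted} gives $\|(1-T_j)\Theta_k^\dagger y\|_P\lesssim(t_j/t_k)^\kappa\|y\|_P$ for $j\ge k$. Therefore
\begin{equation}\label{eq:input}
\tn{\Theta_k^\dagger y}_P\lesssim\|y\|_P,\qquad y\in\WW.
\end{equation}

The following maximal inequality is the only place where we use that $p<q$.

\begin{lemma}\label{lem:max}
There is a $C_0\ge1$ such that $\EE_P\sup_{l\ge k}\|g\|_l^2\le C_0\tn{g}_P^2$ for all $P$ and $g\in\HH$.
\end{lemma}
\begin{proof}
For $F\ge0$ define
\[
\mc P_jF(x):=\frac1{V(x,t_j)}\int\Big(1+\frac{\rho(x,y)}{t_j}\Big)^{-D-\alpha}F(y)\dd\mu(y),\qquad\MM_kF(x):=\sup_{j\ge k}\langle F\rangle_{B(x,t_j)}.
\]
For $j\ge k$, \eqref{eq:doubling} and Lemma \ref{lem:sum} give $\mc P_j1\lesssim1$ and
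\begin{equation}\label{eq:Pj}
\mc P_jF\lesssim\MM_kF+\mc P_kF,\qquad\int(\mc P_jF)w_P\dd\mu\lesssim\int Fw_P\dd\mu.
\end{equation}
As $w_P$ is comparable to a constant on each ball of radius $2t_k$, the operator $\MM_k$ is bounded on $L^r(w_P)$ for $r>1$, uniformly in $P$.

Let $G:=\sup_{l\ge k}\mc P_l(|g|^2)$. For a descendant $P'$ of $P$ we have $\|g\|_{P'}^2\lesssim G$ on $Q_{P'}$ and $\PP_{P'}(X\in Q_{P'})\gtrsim1$. Hence $\|g\|_{P'}\lesssim\EE_{P'}G(X)^{1/2}$, and Doob's inequality gives $\EE_P\sup_l\|g\|_l^2\lesssim\int Gw_P\dd\mu$. By \eqref{eq:Pj} it remains to prove
\begin{equation}\label{eq:maxgoal}
\int\MM_k(|g|^2)w_P\dd\mu\lesssim\tn{g}_P^2.
\end{equation}
In the rest of this proof, $p\le2\le q$ denote the exponents in \eqref{eq:OD} for the family $(S_t^*)$. Summing over blocks and using H\"older's inequality, we find
\begin{equation}\label{eq:improve}
\langle|T_jh|^q\rangle_{B(x,2t_j)}^{1/q}\lesssim\mc P_j(|h|^p)(x)^{1/p},
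\end{equation}
with the usual modification if $q=\infty$.

\textit{The case $p<2$.} On $B(x,t_j)$ write $g=T_jg+(1-T_j)g$. By \eqref{eq:improve} and \eqref{eq:Pj},
\[
\MM_k(|g|^2)\lesssim\MM_k(|g|^p)^{2/p}+\mc P_k(|g|^2)+\sum_{j\ge k}\mc P_j\big(|(1-T_j)g|^2\big).
\]
Integration against $w_P$ gives \eqref{eq:maxgoal}.

\textit{The case $q>2$.} The maximal theorem in $L^{q/2}$ and \eqref{eq:improve} give $\langle\MM_j(|T_jh|^2)\rangle_{B(x,t_j)}\lesssim\mc P_j(|h|^2)(x)$. We integrate against $w_P$ and use $\MM_kF\lesssim\MM_jF+\sum_{k\le i<j}\mc P_iF$ to obtain
\[
\int\MM_k(|T_jh|^2)w_P\dd\mu\lesssim(1+j-k)\|h\|_P^2,\qquad j\ge k.
\]
Since the $T_j$ commute and $T_jg\to g$ in $\WW$,
\[
g=T_kg+\sum_{j\ge k}\big(T_{j+1}(1-T_j)g-T_j(1-T_{j+1})g\big).
\]
Now \eqref{eq:maxgoal} follows from Minkowski's inequality and $\|(1-T_j)g\|_P\le\theta^{\kappa(j-k)/2}[g]_P$.
\end{proof}

\section{Reduction to finitely many dimensions}\label{sec:finite}

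The seminorm $[\cdot]_P$ may be small on an infinite-dimensional subspace. The next proposition repairs this and serves as our substitute for the Poincar\'e inequality. It is related to Sz.-Nagy's theorem that a compact, power bounded operator is similar to a contraction \cite{SzN59}. Determinants of Gram matrices are used in a similar spirit to count harmonic functions in \cite{Li97}.

\begin{proposition}\label{prop:poincare}
There are $n\in\NN_1$ and $C>0$ with the following property. For every $J\in\NN_1$ there are quadratic forms $\fd_P$ on $\WW$, indexed by the nodes of level at most $J$, such that
\begin{enumerate}[(i)]
\item\label{it:p1} $0\le\fd_P(g)\le\|g\|_P^2$ on $\WW$, and $\fd_P(g)\ge\frac12\|g\|_P^2$ on a subspace of codimension at most $2n$,
\item\label{it:p2} $\EE_P\sum_{l=k}^J\fd_l(g)\le C\tn{g}_P^2$ for all $P$ and all $g\in\HH$.
\end{enumerate}
\end{proposition}

\subsection{Gram matrices}
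For a linear map $G:\CC^\ell\to\HH$, let $\|G\|_P$ and $[G]_P$ be the Hilbert--Schmidt norm and seminorm induced by $\|\cdot\|_P$ and $[\cdot]_P$. For $i\in\NN_0$ put
\[
\tau^i_P(G):=\min\big\{\|G(1-E)\|_P^2:E\text{ is an orthogonal projection on }\CC^\ell\text{ of rank}\le i\big\}.
\]
This is the sum of all but the $i$ largest eigenvalues of the Gram matrix of $G$ with respect to $(\cdot,\cdot)_P$.

\begin{lemma}\label{lem:drop}
For every $\eta\in(0,1)$ there are $r,n\in\NN_1$ and $C_1>0$ such that the following holds. If $P'$ is a descendant of $P$ of level $k+r$ with $\rho(x_{P'},x_P)\le R_0t_k$, and if $G:\CC^\ell\to\HH$ is linear, then
\[
\tau^i_{P'}(G)\le3\eta\,\tau^i_P(G)+3C_1[G]_P^2\qquad\text{for some }i\in\{0,\dots,n\}.
\]
\end{lemma}
\begin{proof}
\textit{Step 1: compactness.} Let $B:=B(x_P,2R_0t_k)$. By \eqref{eq:doubling} and \eqref{eq:wP} we have $w_{P'}\lesssim\theta^{r\alpha}w_P$ outside $B$ and $w_{P'}\lesssim\theta^{-rD}w_P$ on $B$. We fix $r$ so large that
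\[
\|g\|_{P'}^2\le\tfrac\eta2\|g\|_P^2+C_r\|\one_Bg\|_P^2.
\]
Write $\one_Bg=\one_BT_kg+\one_B(1-T_k)g$. The last term has norm at most $[g]_P$. By \eqref{eq:schur}, the sum of the blocks $\one_Q\one_BT_k\one_R$ with $\rho(x_Q,x_R)>R_1t_k$ has weighted norm $\lesssim R_1^{-\eps/2}$. The number of the other non-zero blocks is bounded in terms of $R_1$, and on their supports $w_P$ is comparable to a single constant. Thus \eqref{eq:LC} shows that $\one_BT_k$ can be approximated in the weighted operator norm to any accuracy, with a rank that depends only on the accuracy and the data. Consequently, there are $n_0$ and $C_1$, depending only on $\eta$ and the data, and an operator $K$ of rank at most $n_0$ such that
\begin{equation}\label{eq:quasicompact}
\|g\|_{P'}^2\le\eta\|g\|_P^2+C_1[g]_P^2+\|Kg\|_P^2,\qquad\|Kg\|_P^2\le C_1\|g\|_P^2,\qquad g\in\HH.
\end{equation}

\textit{Step 2: counting eigenvalues.} Let $\mathsf A$ be the Gram matrix of $G$ for the form $\eta\|\cdot\|_P^2+C_1[\cdot]_P^2$, and let $\mathsf B$ be the Gram matrix for the sum of this form and $\|K\cdot\|_P^2$. Denote their eigenvalues by $a_1\ge a_2\ge\dots$ and $b_1\ge b_2\ge\dots$, continued by zeros. With $\gamma:=1+C_1/\eta$ we have $\mathsf A\le\mathsf B\le\gamma\mathsf A$, and $\mathsf B-\mathsf A$ has rank at most $n_0$. Hence $a_j\le b_j\le\gamma a_j$ and $b_{j+n_0}\le a_j$. Taking the determinant of $\mathsf A^{-1/2}\mathsf B\mathsf A^{-1/2}$ on the range of $\mathsf A$ gives
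\[
\prod_{j:\,a_j>0}\frac{b_j}{a_j}\le\gamma^{n_0}.
\]
So $b_j>2a_j$ for at most $n_1:=\lceil n_0\log_2\gamma\rceil$ indices. Put $n:=n_0n_1$. There is an $i\in\{0,n_0,\dots,n_0n_1\}$ such that $b_j\le2a_j$ whenever $i<j\le i+n_0$. For this $i$, \eqref{eq:quasicompact} gives
\[
\tau^i_{P'}(G)\le\sum_{j>i}b_j\le2\sum_{j=i+1}^{i+n_0}a_j+\sum_{j>i}a_j\le3\big(\eta\,\tau_P^i(G)+C_1[G]_P^2\big).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:poincare}}
\begin{proof}[Proof of Proposition \ref{prop:poincare}]
Let $\eta:=1/(12C_0)$, with $C_0$ from Lemma \ref{lem:max}, and take $r,n,C_1$ from Lemma \ref{lem:drop}.

\textit{Step 1: duality.} Let $\mc K_P$ be the set of operators $\Pi$ on $(\WW,\|\cdot\|_P)$ with $0\le\Pi\le1$ and $\tr\Pi\le n$. It is convex and compact in the weak operator topology. For $\Pi_P\in\mc K_P$ the form $\fd_P(g):=((1-\Pi_P)g,g)_P$ satisfies \ref{it:p1}. For fixed $P$ and $g\in\HH$, the quantity
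\[
\PP(P)\Big(\EE_P\sum_{l=k}^J\fd_l(g)-C\tn{g}_P^2\Big)
\]
is a continuous affine function on the product of the sets $\mc K_{P'}$. We need a point where all these functions are non-positive. By compactness and the separation theorem in $\RR^\ell$, it suffices that every finite convex combination of them is non-positive somewhere. The coefficients of the combination can be absorbed into $g$.

So let $(P_\nu,g_\nu)$, $1\le\nu\le\ell$, be given and let $k_\nu$ be the level of $P_\nu$. For a node $P$ define $G_P:\CC^\ell\to\HH$ by $G_Pe_\nu:=g_\nu$ if $P$ is a descendant of $P_\nu$, and $G_Pe_\nu:=0$ otherwise. Let $\Pi_P$ be the orthogonal projection onto the span of the first $n$ left singular vectors of $G_P$. Then $\sum_\nu\fd_P(G_Pe_\nu)=\tau^n_P(G_P)$. It therefore suffices to prove
\begin{equation}\label{eq:dual}
\EE\sum_{l=0}^J\tau^n_l(G_l)\lesssim B:=\sum_\nu\PP(P_\nu)\tn{g_\nu}_{P_\nu}^2.
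\end{equation}
Note that \eqref{eq:decay} implies
\begin{equation}\label{eq:smoothsum}
\EE\sum_{l\ge0}\big([G_l]_l^2+[G_l]_{l+r}^2\big)\lesssim B.
\end{equation}

\textit{Step 2: drops.} For $i\in\{0,\dots,n\}$, call $l\in\{0,\dots,J\}$ an \emph{$i$-drop} if
\[
\tau^i_{l+r}(G_l)\le3\eta\,\tau^i_l(G_l)+3C_1[G_l]_l^2.
\]
This event belongs to $\mc F_{l+r}$. By Lemma \ref{lem:drop} and \eqref{eq:near}, the conditional probability given $\mc F_l$ that $l$ is an $i$-drop for some $i$ is at least $\frac12$. Since $\tau^n\le\tau^i$,
\[
\EE\,\tau_l^n(G_l)\le2\sum_{i=0}^n\EE\big[\one_{\{l\text{ is an }i\text{-drop}\}}\tau_l^i(G_l)\big].
\]
Fix $i$ and a residue class modulo $r$, and let $\mc D$ be the random set of $i$-drops in this class. To prove \eqref{eq:dual} it is enough to show that
\[
Z:=\EE\sum_{l\in\mc D}\tau^i_l(G_l)\lesssim B.
\]
By \eqref{eq:decay} we know that $Z\le(J+1)B<\infty$.

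\textit{Step 3: absorption.} Let $E_l$ be an $\mc F_{l+r}$-measurable projection attaining the minimum in $\tau^i_{l+r}(G_l)$. If $l<l'$ are consecutive elements of $\mc D$, then $l'\ge l+r$, and so
\[
\tau^i_{l'}(G_{l'})\le\|G_{l'}(1-E_l)\|_{l'}^2\le2\sup_{j\ge l+r}\|G_l(1-E_l)\|_j^2+2\sum_{\nu:\,l<k_\nu\le l'}\one_{P_\nu}\sup_{j\ge k_\nu}\|g_\nu\|_j^2.
\]
For the first element $l'$ of $\mc D$ the same bound holds without the first term and with the sum taken over $k_\nu\le l'$. We sum over $l'\in\mc D$, noting that each $\nu$ occurs at most once. Lemma \ref{lem:max}, applied at the nodes $P_\nu$ and at the nodes of level $l+r$, gives
\[
Z\le2C_0\,\EE\sum_{l\in\mc D}\big(\tau^i_{l+r}(G_l)+[G_l]_{l+r}^2\big)+2C_0B.
\]
By the definition of a drop and \eqref{eq:smoothsum}, the right-hand side is at most $6C_0\eta Z+C'B=\frac12Z+C'B$. Hence $Z\le2C'B$, with $C'$ depending only on the data.
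\end{proof}

\section{The quadratic estimate and the \texorpdfstring{$\Hinf$}{H-infinity}-calculus}\label{sec:QE}

We now combine the preceding sections to obtain the following Littlewood--Paley inequality.

\begin{theorem}[Quadratic estimate]\label{thm:QE}
Let $(S_t)_{t>0}$ be admissible. Then
\[
\int_0^\infty\big(\|\Theta_tf\|^2+\|\Theta_t^*f\|^2\big)\frac{\dd t}{t}\le C\|f\|^2,\qquad f\in L^2,
\]
where the constant $C$ only depends on the data.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:QE}}
\begin{proof}[Proof of Theorem \ref{thm:QE}]
Since $(S_t^*)$ is admissible too, we only have to treat $\Theta_t$. Let $P_0$ be the root of the tree of Section \ref{sec:weights} and let $J\in\NN_1$. We will show that
\begin{equation}\label{eq:goal}
\sum_{l=0}^J\|\Theta_lf\|_{P_0}^2\lesssim\|f\|_{P_0}^2,\qquad f\in\WW,
\end{equation}
uniformly in $J$, $t_0$ and $Q_0$. This suffices. Indeed, $w_{P_0}$ is a multiple of $v_{Q_0}$ and $\sum_{Q_0}v_{Q_0}\eqsim1$, so we may replace $\|\cdot\|_{P_0}$ by $\|\cdot\|$. It follows that $\sum_{l\in\mathbb Z}\|\Theta_{\theta^lt}f\|^2\lesssim\|f\|^2$ for all $t>0$, and we integrate over $t\in[\theta,1]$.

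\textit{Step 1: the spaces $F_P$.} Take $n$ and $\fd_P$ from Proposition \ref{prop:poincare}. On $\HH$ define
\[
\fe_P(g):=\fd_P(g)+[g]_P^2,\qquad\fn_P(g):=\|g\|_P^2+\EE_P\sum_{l=k}^J\fe_l(g).
\]
By Proposition \ref{prop:poincare}\ref{it:p2} and \eqref{eq:decay} there is a $C_2\ge1$ such that
\begin{equation}\label{eq:n}
\tn{g}_P^2\le\fn_P(g)\le C_2\tn{g}_P^2,\qquad\text{and}\qquad\fn_P=\fe_P+\EE_P\fn_{k+1}\quad\text{if }k<J.
\end{equation}
Let $c:=1/(2C_2)$. The form $\fe_P$ is represented by a bounded non-negative operator on the Hilbert space $(\HH,\fn_P)$. Let $\pi_P$ be its spectral projection for the interval $[0,c)$, and let $F_P$ be the range of $\pi_P$ with the inner product $\fn_P$. By Proposition \ref{prop:poincare}\ref{it:p1} we have $\fe_P\ge c\,\fn_P$ on a subspace of codimension at most $2n$. Hence $\dim F_P\le2n$. Moreover,
\begin{equation}\label{eq:fast}
\fn_P((1-\pi_P)g)\le c^{-1}\fe_P(g),\qquad g\in\HH.
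\end{equation}
For $g\in F_P$ we have $[g]_P^2\le\fe_P(g)\le\frac12\tn{g}_P^2$, and therefore
\begin{equation}\label{eq:slow}
[g]_P\le\|g\|_P,\qquad\fn_P(g)\le2C_2\|g\|_P^2,\qquad g\in F_P.
\end{equation}
For a child $P'$ of $P$ let $U_{P'}:=\pi_{P'}|_{F_P}$. By \eqref{eq:n}, the operator $L_P$ of Section \ref{sec:Tb} satisfies
\begin{equation}\label{eq:L}
\fn_P(L_Pg,g)=\fe_P(g)+\EE_P\fn_{k+1}((1-\pi_{k+1})g)\ge0,\qquad g\in F_P,\ k<J.
\end{equation}

\textit{Step 2: every function defines a trajectory.} For $f\in\WW$ define $u_P\in\HH$ by
\[
\fn_P(u_P,g)=(f,g)_P,\qquad g\in\HH,
\]
and put $\xi_P=\xi_P(f):=\pi_Pu_P$. The function $u_P$ minimises $\|f-g\|_P^2+\EE_P\sum_{l=k}^J\fe_l(g)$ over $g\in\HH$. Denote the minimum by $m_P$. Then $0\le m_P\le\|f\|_P^2$, and using $u_P$ as a competitor at the children gives $m_P\ge\fe_P(u_P)+\EE_Pm_{k+1}$. Thus
\begin{equation}\label{eq:energy}
\EE_P\sum_{l=k}^J\fe_l(u_l)\le\|f\|_P^2.
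\end{equation}
For $k<J$ and $g\in F_P$, \eqref{eq:wP} gives
\begin{align*}
\fn_P(\xi_P,g)&=(f,g)_P=\EE_P\fn_{k+1}(u_{k+1},g)\\
&=\EE_P\fn_{k+1}(\xi_{k+1},U_{k+1}g)+\EE_P\fn_{k+1}\big((1-\pi_{k+1})u_{k+1},(1-\pi_{k+1})g\big).
\end{align*}
By \eqref{eq:fast} and \eqref{eq:L}, the inequality \eqref{eq:traj} holds with $\delta_P^2:=c^{-1}\EE_P\fe_{k+1}(u_{k+1})$. For $k=J$ it holds with $\delta_P:=\|f\|_P$. So $f$ defines a trajectory starting at any node $P$, and by \eqref{eq:energy} its energy is at most $(1+c^{-1})\|f\|_P^2$.

\textit{Step 3: the output.} By \eqref{eq:input}, the operator $\Theta_k^\dagger$ is uniformly bounded from $(\WW,\|\cdot\|_P)$ to $(\HH,\fn_P)$. Let $Z_P$ be its adjoint, so that $Z_Pu_P=\Theta_kf$. Define $a_P$ by $\fn_P(a_P\xi,\xi):=\|Z_P\xi\|_P^2$ for $\xi\in F_P$. From \eqref{eq:fast} and \eqref{eq:energy} we get
\[
\EE_P\sum_{l=k}^J\|\Theta_lf-Z_l\xi_l\|_l^2\lesssim\|f\|_P^2.
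\]
Since $\EE_P\|\Theta_lf\|_l^2=\|\Theta_lf\|_P^2$, the output $\mc S$ of the trajectory of $f$ starting at $P$ satisfies
\begin{equation}\label{eq:output}
\Big|\mc S^{1/2}-\Big(\sum_{l=k}^J\|\Theta_lf\|_P^2\Big)^{1/2}\Big|\lesssim\|f\|_P.
\end{equation}

\textit{Step 4: test functions.} By \eqref{eq:slow} and Lemma \ref{lem:weighted}\ref{it:w3},
\[
\|g-S_j^\dagger g\|_P\lesssim(t_j/t_k)^{\kappa/2}\|g\|_P,\qquad g\in F_P,\ j\ge k.
\]
Take $j=k+j_0$, where $j_0$ is large and depends only on the data. Then $\|S_j^\dagger g\|_P\ge\frac12\|g\|_P\gtrsim\fn_P(g)^{1/2}$ on $F_P$. The restriction of $S_j^\dagger$ to $F_P$ is the adjoint of the map $h\mapsto\xi_P(S_jh)$ from $(\WW,\|\cdot\|_P)$ to $F_P$. Hence for each $\xi\in F_P$ there is an $h\in\WW$ such that $b:=S_jh$ satisfies
\[
\xi_P(b)=\xi,\qquad\|h\|_P^2\lesssim\fn_P(\xi).
\]
Since $\Theta_lb=S_l(1-S_l)S_jh$, Lemma \ref{lem:weighted}\ref{it:w1} and \ref{it:w2} give $\|b\|_P^2+\sum_{l\ge k}\|\Theta_lb\|_P^2\lesssim\|h\|_P^2$. By Step 2 and \eqref{eq:output}, the trajectory of $b$ starting at $P$ satisfies $\mc E+\mc S\lesssim\fn_P(\xi)$.

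We have verified the hypothesis of Theorem \ref{thm:Tb}, with $2n$ in place of $n$ and a constant $K$ that only depends on the data. We apply its conclusion to the trajectory of $f$ starting at $P_0$. Together with Step 2 and \eqref{eq:output}, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:kernel} and \ref{thm:general}}
\begin{proof}[Proof of Theorem \ref{thm:general}]
For both families, sectoriality gives $\|(1-S_s)u\|\lesssim s^m\|Au\|$ on the domain of $A$, and $\|AS_t\|\lesssim t^{-m}$. Hence \eqref{eq:AO} holds and $(S_t)$ is admissible. We have $\Theta_t=\psi(t^mA)$ with $\psi=(1-\phi)\phi$, where $\phi(z)=(1+z)^{-\ell}$ or $\phi(z)=e^{-z}$. In both cases $\psi\in\Hinf_0(\Sigma_\sigma)$ for some $\sigma>\om(A)$. The result follows from Theorems \ref{thm:QE} and \ref{thm:Mc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
By \eqref{eq:doubling} and \eqref{eq:poisson}, the family $S_t=e^{-t^mA}$ satisfies \eqref{eq:OD} with $p=1$ and $q=\infty$. Moreover, the Hilbert--Schmidt norms of the operators $\one_{B(x,t)}S_t\one_{B(y,t)}$ are uniformly bounded. Thus their $n$-th singular values are $\lesssim n^{-1/2}$, which is \eqref{eq:LC}. Now Theorem \ref{thm:general} applies.
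\end{proof}

\section{Elliptic boundary value problems}\label{sec:BVP}

In this section $\XX=\RR^d$ and $\OO$ is a bounded Lipschitz domain. We deduce \eqref{eq:OD} from \eqref{eq:apriori} by Davies' method of exponential weights. The weighted estimates then follow by applying Theorem \ref{thm:QE} to a conjugated family.

\begin{lemma}\label{lem:davies}
Let $p\in(1,\infty)$, assume $(\mathrm E_p)$ and let $\nu>0$ be large. Then $\nu+A_p$ is sectorial of angle at most $\om$. For $z\in\Sigma_{\pi-\om}$ put $t:=|z|^{-1/m}$ and $R_z:=z(z+\nu+A_p)^{-1}$. There is a $\delta>0$ such that for all such $z$ and all $\xi\in\RR^d$ with $|\xi|\le\delta/t$, the operator $R_z^\xi:=e^{\xi\cdot x}R_ze^{-\xi\cdot x}$ satisfies
\begin{align}
\|R_z^\xi f\|_{L^p}+t\|R_z^\xi f\|_{W^{1,p}}&\lesssim\|f\|_{L^p},\label{eq:davies1}\\
\|R_z^\xi f\|_{L^q}&\lesssim t^{\frac dq-\frac dp}\|f\|_{L^p},\qquad0\le\tfrac1p-\tfrac1q<\tfrac1d.\label{eq:davies2}
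\end{align}
\end{lemma}
\begin{proof}
For $z\in\Sigma_{\pi-\om}\cup\{0\}$, the number $\lambda:=z+\nu$ lies in $\Sigma_{\pi-\om}$ and $|\lambda|\gtrsim|z|+\nu$. For large $\nu$ we thus have $|\lambda|\ge\lambda_p$, and sectoriality follows from $(\mathrm E_p)$ with $g_j=0$.

Let $u:=R_z^\xi f$, and let $\mc A^\xi$ and $\mc B_j^\xi$ be obtained by replacing $\partial$ by $\partial-\xi$. Then $(\lambda+\mc A^\xi)u=zf$ and $\Tr\mc B_j^\xi u=0$. So $g_j:=(\mc B_j-\mc B_j^\xi)u$ has the same trace as $\mc B_ju$. Each term of $\mc A-\mc A^\xi$ and $\mc B_j-\mc B_j^\xi$ contains a factor $\xi$, and $|\xi|\lesssim\delta|\lambda|^{1/m}$. For $\delta\le1$ this gives
\[
\|(\mc A-\mc A^\xi)u\|_{L^p}+\sum_j\|g_j\|_{m-m_j,p,\lambda}\lesssim\delta\|u\|_{m,p,\lambda}.
\]
If $\delta$ is small, \eqref{eq:apriori} yields $\|u\|_{m,p,\lambda}\lesssim|z|\|f\|_{L^p}$, and \eqref{eq:davies1} follows. Stein's extension operator is bounded on $L^p$ and on $W^{1,p}$. Hence \eqref{eq:davies2} follows from \eqref{eq:davies1} and the rescaled Sobolev embedding on $\RR^d$.
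\end{proof}

Estimates of the form \eqref{eq:davies2} can be composed. Choosing $\xi$ along the line through the centres of two balls $B$ and $B'$ turns them into estimates for the block between $B'$ and $B$, with the additional factor $e^{-\delta\dist(B,B')/t}$.

\begin{proof}[Proof of Theorem \ref{thm:BVP}]
Let $A:=\nu+A_2$ and $S_t:=(1+t^mA)^{-d}$.

\textit{Step 1: proof of \ref{it:BVP1}.} By Lemma \ref{lem:davies}, the estimate \eqref{eq:OD} holds with $p=2$ and some $q>2$. By \eqref{eq:davies1}, Stein's extension $u$ of $S_tf$ satisfies $\|u\|_{L^2(\RR^d)}+t\|\nabla u\|_{L^2(\RR^d)}\lesssim\|f\|$. After scaling, $\one_{B(x,t)}S_t$ therefore factors with uniform bounds through the compact embedding of $W^{1,2}$ into $L^2$ on the unit ball. This gives \eqref{eq:LC}, and Theorem \ref{thm:general} applies.

\textit{Step 2: weighted quadratic estimates.} Now assume $(\mathrm E_p)$ for all $p$. The resolvents of the operators $A_p$ are consistent, since $\OO$ is bounded. Fix $K\ge1$ and let $v$ be a weight with $[v]_{A_2(\RR^d)}\le K$. All constants below depend on $v$ only through $K$. By the reverse H\"older inequality there is a $\gamma>1$ with $[v^\gamma]_{A_2(\RR^d)}\lesssim1$. For $B=B(x,t)$ and $B'=B(y,t)$ this implies
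\begin{equation}\label{eq:A2}
\langle v^\gamma\rangle_B^{\frac1{2\gamma}}\langle v^{-\gamma}\rangle_{B'}^{\frac1{2\gamma}}\lesssim(1+|x-y|/t)^d.
\end{equation}
Choose $q<\infty$ with $\frac1{q_1}:=\frac1q+\frac1{2\gamma}<\frac12$. Suppose that a family $(T_t)$ satisfies
\begin{equation}\label{eq:class}
\|\one_BT_t\one_{B'}\|_{L^{q'}\to L^q}\lesssim t^{\frac dq-\frac d{q'}}(1+|x-y|/t)^{-2d-1}.
\end{equation}
By H\"older's inequality and \eqref{eq:A2}, the family $v^{1/2}T_tv^{-1/2}$ then satisfies \eqref{eq:OD} with the exponents $(q_1',q_1)$ and $\eps=1$. In particular, $(T_t)$ is uniformly bounded on $L^2(v)$. The same argument applies to $v^\beta$ if $\beta>1$ is close to $1$.

Divide $[1/q,1/q']$ into $d$ equal parts and take $\nu$ so large that Lemma \ref{lem:davies} applies to the corresponding exponents and to $p=2$. Then $S_t$ satisfies \eqref{eq:class}, even with exponential decay. We claim that $\widetilde S_t:=v^{1/2}S_tv^{-1/2}$ is admissible. We have just seen \eqref{eq:OD}, and \eqref{eq:AO} follows by Stein--Weiss interpolation between $L^2$ and $L^2(v^\beta)$.

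For \eqref{eq:LC} we may assume that $|x-y|/t$ is bounded, since the other blocks have small norm. Given $\Lambda\ge1$, let $E\subseteq B$ be the set where $v^\gamma>\Lambda\langle v^\gamma\rangle_B$, and let $E'\subseteq B'$ be the set where $v^{-\gamma}>\Lambda\langle v^{-\gamma}\rangle_{B'}$. Both have measure at most $|B|/\Lambda$. By the $L^{q_1'}$--$L^{q_1}$ bound, $\one_B\widetilde S_t\one_{B'}$ differs from $\one_{B\setminus E}\widetilde S_t\one_{B'\setminus E'}$ by $O(\Lambda^{1/q_1-1/2})$ in $\mc L(L^2)$. By \eqref{eq:A2}, the singular values of the latter operator are at most $C\Lambda$ times those of $\one_BS_t\one_{B'}$. So \eqref{eq:LC} follows from Step 1, and the claim is proved. Theorem \ref{thm:QE} now gives
\begin{equation}\label{eq:weightedQE}
\int_0^\infty\|\Theta_tu\|_{L^2(v)}^2\frac{\dd t}t\lesssim\|u\|_{L^2(v)}^2,\qquad\int_0^\infty\|\Theta_t^*g\|_{L^2(v^{-1})}^2\frac{\dd t}t\lesssim\|g\|_{L^2(v^{-1})}^2.
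\end{equation}

\textit{Step 3: proof of \ref{it:BVP2}.} Let $f\in\Hinf_0(\Sigma_\sigma)$ with $\|f\|_{\Hinf(\Sigma_\sigma)}\le1$. The Cauchy integral and Lemma \ref{lem:davies} with $p=2$ give
\[
\|\one_Bf(A)\Theta_t^{2d+1}\one_{B'}\|\lesssim\int_0^\infty\min\Big\{\frac st,\frac ts\Big\}^{2d+1}e^{-\delta\dist(B,B')/s}\frac{\dd s}s\lesssim\Big(1+\frac{|x-y|}t\Big)^{-2d-1}.
\]
The blocks of $\Theta_t$ satisfy $L^{q'}$--$L^2$ and $L^2$--$L^q$ bounds with exponential decay. Composing with $\Theta_t$ on both sides, we see that $f(A)\Theta_t^{2d+3}$ satisfies \eqref{eq:class}. It is thus uniformly bounded on $L^2(v)$. For $u,g\in L^\infty$, Calder\'on's reproducing formula gives, with a constant $c>0$,
\[
(f(A)u,g)=c\int_0^\infty\big(f(A)\Theta_t^{2d+3}\,\Theta_tu,\Theta_t^*g\big)\frac{\dd t}t.
\]
By \eqref{eq:weightedQE} and duality, $\|f(A)u\|_{L^2(v)}\lesssim\|u\|_{L^2(v)}$.

Finally, let $p\in(1,\infty)$ and $w\in A_p(\RR^d)$. In its quantitative form \cite{Du11}, Rubio de Francia's extrapolation theorem provides a $K$, depending only on $d$, $p$ and $[w]_{A_p(\RR^d)}$, such that a uniform estimate on $L^2(v)$ for all $v$ with $[v]_{A_2(\RR^d)}\le K$ implies the corresponding estimate on $L^p(w)$. Our choice of $\nu$ depends on $v$ only through $K$, so the weighted estimate in \ref{it:BVP2} follows. The last assertion follows from the case $w=1$ and the consistency of the resolvents.
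\end{proof}

\end{document}
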